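\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[left=2.7cm,right=2.7cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\setlist{nosep}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\bH}{{\mathbf H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Backward Pseudolocality of Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

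\begin{document}

\begin{abstract}
We prove backward pseudolocality for mean curvature flow with no assumption on the mean curvature.
It holds with uniform constants, in every dimension and codimension, under an entropy bound less than $2$.
It also holds for every flow of closed embedded surfaces in $\R^3$, with a constant depending on the flow.
Examples in codimension two show that the number $2$ is optimal.
The estimates follow from an $\epsilon$-regularity theorem for Brakke flows whose only smallness hypothesis concerns the support of a single time-slice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper studies whether regularity of one time-slice of a mean curvature flow forces regularity at earlier times.
Background on the flow and its weak solutions can be found in \cite{Ec04,Il94}.
The local regularity theorem of Brakke \cite{Br78} and its later versions \cite{Wh05,KT14,ST24} all use information from the past: the flow has to be close to a plane over a time interval, or its Gaussian density ratios have to be close to one.
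In their work on the extension problem, Li--Wang \cite{LW19} showed that a curvature bound on one time-slice is enough, provided the mean curvature is bounded in spacetime.
We remove the assumption on the mean curvature and find the entropy at which the resulting statement stops being true.

\subsection{Backward pseudolocality}
Pseudolocality says that a region which is nearly flat at one time stays regular for a definite later time, whatever happens far away.
For mean curvature flow it goes back to Ecker--Huisken \cite{EH91} and Chen--Yin \cite{CY07}.
Backward pseudolocality makes the same assertion for a definite earlier time.
One consequence is that a curvature bound on a ball in a time-slice controls all derivatives of the curvature there, as it does for a minimal submanifold.

For Ricci flow, a backward estimate appears in Perelman's work in dimension three \cite[Proposition 6.4]{Pe03}.
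Chen--Wang \cite{CW12} and Bamler--Zhang \cite{BZ17} proved versions in all dimensions under a bound on the scalar curvature, and Bamler \cite[Theorem 2.47]{Ba20} removed that bound.
The theorem of Li--Wang is the counterpart of the results with bounded scalar curvature.
To our knowledge, it has remained open whether Bamler's theorem has a counterpart for mean curvature flow.

The Ricci flow argument does not carry over.
It rests on the scalar curvature being a supersolution of the heat equation that is almost nonnegative at small scales, so that its smallness propagates into the past.
The mean curvature has no sign in general.
We use backward uniqueness instead.
The combination of blow-up and backward uniqueness is due to Escauriaza--Seregin--\v{S}ver\'ak \cite{ESS03}, for the Navier--Stokes equations.
L.~Wang \cite{Wa14} adapted their Carleman estimates to show that a shrinker with a smoothly conical end is determined by its cone.
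In our situation no regularity of the shrinker is given, even near infinity, and it has to be proved first.

\subsection{Structure of the paper}
The results are stated in \S\ref{sec:results} and the method is outlined in \S\ref{sec:ideas}.
Terminology is fixed in \S\ref{sec:notation}.
Section \ref{sec:rigidity} proves a rigidity theorem for shrinkers whose final time-slice contains a plane.
Section \ref{sec:proofs} derives the regularity theorems from it, and Section \ref{sec:examples} constructs the counterexamples.
Appendix \ref{sec:prelim} states the results from the literature on which we rely.

\subsection{Statement of main results}\label{sec:results}
Our first result is local and holds in every dimension and codimension.
For a closed flow, its entropy hypothesis is satisfied as soon as the initial entropy is at most $\Lambda$.

\begin{Theorem}[Backward pseudolocality]\label{thm:main}
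Given $1\leq n<N$, $\Lambda<2$ and $\alpha\in(0,1)$, one can find $\epsilon(n,N,\Lambda,\alpha)>0$ with the following property.

Let $F:\Sigma^n\times I\to\R^N$ be a smooth mean curvature flow in the ball $U=B(F(p_0,t_0),r)$, where $[t_0-r^2,t_0]\subset I$.
Suppose that its entropy in $U$ is at most $\Lambda$ and that
\begin{equation}\label{eq:hyp}
|A|(\cdot,t_0)\leq(\alpha r)^{-1}\qquad\text{on }B_{t_0}(p_0,r).
\end{equation}
Then
\begin{equation}\label{eq:concl}
|A|\leq(\epsilon r)^{-1}\qquad\text{on }B_{t_0}(p_0,(1-\alpha)r)\times\big([t_0-(\epsilon r)^2,t_0+(\epsilon r)^2]\cap I\big).
\end{equation}
\end{Theorem}

For embedded surfaces, the multiplicity one theorem of Bamler--Kleiner \cite{BK23} lets us drop the entropy hypothesis.
The constant is then uniform up to the singular time.

\begin{Theorem}[Embedded surfaces]\label{thm:surfaces}
Let $F:\Sigma^2\times[0,T)\to\R^3$ be a mean curvature flow of closed embedded surfaces and let $\alpha\in(0,1)$.
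There is $\epsilon(F,\alpha)>0$ such that \eqref{eq:hyp} implies \eqref{eq:concl} for all $(p_0,t_0)\in\Sigma\times(0,T)$ and $0<r\leq\sqrt{t_0}$.
\end{Theorem}

\begin{Corollary}\label{cor:derivatives}
In either theorem, \eqref{eq:hyp} implies that for all $k\geq0$,
\[
|\nabla^kA|(\cdot,t_0)\leq C_kr^{-1-k}\qquad\text{on }B_{t_0}(p_0,(1-\alpha)r),
\]
where $C_k$ depends only on $k$ and on the quantities that determine $\epsilon$.
\end{Corollary}

These estimates come from a regularity theorem for weak flows.
Below, $M_t$ is the set of points reached by the flow at time $t$, and $\rho(x,t)$ is the size of the largest backward parabolic neighborhood of $(x,t)$ in which the flow is a single smooth, nearly flat graph.
The hypothesis \eqref{eq:shadow} is one-sided.
It asks the time-slice to pass near every point of a flat disc, and says nothing about the rest of the slice or about its measure.

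\begin{Theorem}[$\epsilon$-regularity from one time-slice]\label{thm:eps}
Let $\M$ be one of the following, defined on a time interval containing $(t_0-r^2,t_0)$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item an $n$-dimensional cyclic integral Brakke flow in $B(x_0,r)\subset\R^N$ with entropy at most $\Lambda<2$;
\item the flow $F$ of Theorem \ref{thm:surfaces}, with $t_0=T$ allowed.
\end{enumerate}
There is $\delta\in(0,\frac12)$, depending only on $n,N,\Lambda$ in case \textup{(a)} and only on $F$ in case \textup{(b)}, with the following property.
If some $n$-plane $P$ through $x_0$ satisfies
\begin{equation}\label{eq:shadow}
\dist(y,M_{t_0})\leq\delta r\qquad\text{for all }y\in P\cap B(x_0,r),
\end{equation}
then $\rho(x,t)\geq\delta r$ whenever $x\in M_t$, $|x-x_0|\leq\delta r$ and $|t-t_0|\leq(\delta r)^2$.
\end{Theorem}

In particular, a singularity cannot form without being visible in the time-slice where it occurs.

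\begin{Corollary}\label{cor:detect}
For a flow as in Theorem \ref{thm:eps}, a point $x\in M_t$ is regular if and only if $M_t$ contains an $n$-dimensional $C^1$ submanifold without boundary passing through $x$.
Hence the singular points at time $t$ are exactly the points at which the set $M_t$ fails to be an $n$-dimensional $C^1$ submanifold.
\end{Corollary}

Two crossing planes show that Theorem \ref{thm:eps}(a) fails for $\Lambda=2$.
A static example cannot contradict \eqref{eq:concl}, but the threshold turns out to be the same for Theorem \ref{thm:main}.

\begin{Theorem}[Sharpness]\label{thm:sharp}
Let $\alpha=\frac12$.
\begin{enumerate}
\item If $n\geq2$, $N\geq n+2$ and $\Lambda>2$, then no $\epsilon>0$ has the property in Theorem \ref{thm:main}.
\item There is an absolute constant $\Lambda_0$ such that, for every $n\geq1$ and $\epsilon>0$, some flow of complete embedded hypersurfaces in $\R^{n+1}$ with entropy at most $\Lambda_0$ satisfies \eqref{eq:hyp} and violates \eqref{eq:concl}, with $[t_0-r^2,t_0]\subset I$.
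\end{enumerate}
\end{Theorem}

We do not determine the optimal entropy bound in Theorem \ref{thm:main} for curves or for hypersurfaces.
The flows in part (1) have boundary outside $U$, so that part concerns the local statement.
The constants $\epsilon$ and $\delta$ come from compactness and are not explicit.

\subsection{Main ideas}\label{sec:ideas}
The rigidity behind Theorem \ref{thm:eps} is that a shrinker whose time-zero slice contains a plane $P$ must be $P$.
If the flow were known to be a smooth graph over a half-space of $P$ shortly before time zero, backward uniqueness would make that graph flat.
We obtain this smoothness by dimension reduction.
A tangent flow at a point of $P$ has the same property as the original shrinker and, unless the point lies in a direction of translation invariance, one more symmetry.

It remains to spread the flat piece over the whole shrinker.
This is where the hypotheses enter.
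They prevent the singular set from disconnecting $P$, and they leave no room for a second shrinker that disappears at time zero.

At entropy $2$ a new phenomenon appears.
Two nearly coincident sheets can be joined in a tiny region of high curvature, which crosses a ball at any prescribed speed and leaves two flat sheets behind.
We construct such flows as Lagrangian translators, by smoothing the branch point of a doubly covered disc.

\subsection{Notation and convention}\label{sec:notation}
\begin{itemize}
\item (Smooth flows). A smooth mean curvature flow in an open set $U$ is a family of immersions $F(\cdot,t)$ of a compact manifold $\Sigma$, possibly with boundary, with $\partial_tF=\bH$ and $F(\partial\Sigma\times I)\cap U=\emptyset$.
Its second fundamental form is $A$.
\item (Balls). $B(x,r)$ is a Euclidean ball and $B_t(p,r)\subset\Sigma$ is an intrinsic ball at time $t$.
\item (Cyclic flows). An integral varifold is cyclic if its associated flat chain mod $2$ has no boundary \cite{Wh09}.
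An integral Brakke flow $\M=(\mu_t)_{t\in I}$ in $U$ is cyclic if almost every $\mu_t$ is.
The area measures of a smooth flow in $U$, restricted to $U$, form a cyclic integral Brakke flow.
\item (Entropy). The entropy of $\M$ in $U$ is
\[
\sup_{t\in I}\ \sup_{x\in\R^N,\,\tau>0}\ \int_U(4\pi\tau)^{-n/2}e^{-|y-x|^2/4\tau}\,d\mu_t(y).
\]
\item (Time-slices $M_t$). The Gaussian density $\Theta(x,t)$ is defined for $x\in U$ and $\inf I<t\leq\sup I$.
We set $M_t:=\{x:\Theta(x,t)\geq1\}$.
For a smooth flow and $t\in I$, this is $F(\Sigma,t)\cap U$.
\item (Regularity scale $\rho$). For $x\in M_t$, let $\rho(x,t)$ be the supremum of all $s>0$ with the following property, or $0$ if there are none.
The set $B(x,2s)\times(t-s^2,t)$ lies in $U\times I$ and, in suitable orthonormal coordinates centered at $x$, the sets $M_{t'}\cap(B^n_s\times B^{N-n}_s)$ for $t-s^2<t'\leq t$ are the graphs of a smooth solution $u$ of
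\begin{equation}\label{eq:graph}
\partial_tu=g^{ij}\partial_i\partial_ju,\qquad g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju,
\end{equation}
with $|Du|+s|D^2u|+s|\partial_tu|\leq\frac14$.
This property passes to smaller $s$.
We call $(x,t)$ regular if $\rho(x,t)>0$.
In that case interior parabolic estimates give
\begin{equation}\label{eq:scale}
|A|\leq\rho^{-1},\qquad|\nabla^kA|\leq C(n,N,k)\rho^{-1-k}\qquad\text{at }(x,t).
\end{equation}
\item (Rescaling). $s^{-1}(\M-X)$ is the flow obtained by moving the spacetime point $X$ to the origin and applying $(x,t)\mapsto(x/s,t/s^2)$.
\item (Shrinkers). A shrinker is an integral varifold $S$ in $\R^N$ of finite entropy with $\bH=-x^\perp/2$.
We identify it with the flow $(\sqrt{-t}\,S)_{t<0}$, and write $S_0$ for the time-zero slice of this flow.
Planes have dimension $n$ and multiplicity one.
\end{itemize}

\section{A rigidity theorem for shrinkers}\label{sec:rigidity}
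This section shows that a shrinker which contains a plane at time zero is that plane.
There are two steps.
\begin{itemize}
\item Lemma \ref{lem:tame}: for the shrinkers we meet, one flat piece determines the whole shrinker.
\item Proposition \ref{prop:rigidity}: a plane in the time-zero slice produces a flat piece.
\end{itemize}

\begin{Definition}
A shrinker $S$ is \emph{tame} if the following implication holds for every plane $P$ through the origin: if $\spt S\cap O=P\cap O\neq\emptyset$ for some open set $O$, then $S=P$.
It is \emph{completely tame} if it is tame and so is every shrinker obtained from it by repeatedly taking tangent flows at points of the time-zero slice.
\end{Definition}

\begin{Lemma}\label{lem:tame}
A shrinker $S$ is tame in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S$ is cyclic and has entropy less than $2$;
\item $S$ is a smooth properly embedded hypersurface of multiplicity one.
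\end{enumerate}
\end{Lemma}
\begin{proof}
Suppose $\spt S\cap O=P\cap O\neq\emptyset$.

(a) Let $Z\subset\spt S$ be the closed set of points near which $\spt S$ is not a smooth embedded $n$-manifold.
We first check that $\mathcal H^{n-1}(Z)=0$.
Since $S$ has locally bounded mean curvature, its tangent cones are stationary integral cones.
They are cyclic by Theorem \ref{thm:compactness}, and their density is at most the entropy of $S$.
If such a cone is invariant along an $(n-1)$-dimensional subspace, then it consists of $m$ half-planes, counted with multiplicity.
Its density is $m/2<2$, and $m$ is even because the cone is cyclic.
So $m=2$, and stationarity makes the cone a plane.
By Allard's theorem the corresponding point is not in $Z$.
Almgren's stratification (see \cite{Wh97}) now gives $\dim Z\leq n-2$, with $Z=\emptyset$ if $n=1$.
In particular, $P\setminus Z$ is connected.

Let $G$ be the set of points of $P\setminus Z$ near which $\spt S$ coincides with $P$.
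It is nonempty and open in $P\setminus Z$.
Let $x\in P\setminus Z$ be a limit point of $G$.
Then $x\in\spt S$, and near $x$ the support is a connected smooth solution of $\bH=-x^\perp/2$, hence real analytic.
It contains an open piece of $P$, so it coincides with $P$ near $x$.
Thus $G=P\setminus Z$.

Consequently $S':=S-P$ is an integral varifold.
The shrinker equation says that
\[
\int\big(\operatorname{div}_SY-\tfrac12\langle x^\perp,Y\rangle\big)\,dS=0\qquad\text{for all }Y\in C^1_c(\R^N,\R^N).
\]
This is linear in the varifold and holds for $P$, so $S'$ is a shrinker.
If $S'\neq0$, then its Gaussian area is at least $1$ by Theorem \ref{thm:tangent}, and that of $S$ is at least $2$.
Hence $S'=0$.

(b) By analyticity and properness, $P$ is a connected component of $S$.
Any other component $S'$ lies in a half-space $\{\ell>0\}$, where $\ell$ is a linear function vanishing on $P$.
On $S'$ we have
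\[
\operatorname{div}\big(e^{-|x|^2/4}\nabla\ell\big)=-\tfrac12\ell\,e^{-|x|^2/4}.
\]
Finite entropy gives polynomial area growth, so this identity can be integrated over $S'$.
We obtain $\int_{S'}\ell\,e^{-|x|^2/4}=0$, which is impossible.
\end{proof}

We now come to the main step.

\begin{Proposition}\label{prop:rigidity}
Let $S$ be a completely tame shrinker and let $P$ be a plane through the origin.
If $P\subset S_0$, then $S=P$.
\end{Proposition}
\begin{proof}
Let $V$ be the largest linear subspace of $P$ along which $S$ is translation invariant.
We use induction on $n-\dim V$.

Suppose $V=P$.
Then $\spt S$ is a nonempty union of planes parallel to $P$.
The union is locally finite, because $S$ has locally finite mass and density at least one on its support.
Each of these planes has $x^\perp=-2\bH=0$.
So $\spt S=P$, and tameness gives $S=P$.

Now suppose $V\neq P$, and let $x\in P\setminus V$.
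Let $\widetilde S$ be a tangent flow of $S$ at $(x,0)$.
It is completely tame, and $P\subset\widetilde S_0$ by upper semicontinuity of the Gaussian density.
It is invariant along $V$, and also along $\R x$ by Theorem \ref{thm:tangent}.
The induction hypothesis gives $\widetilde S=P$.
By Theorem \ref{thm:brakke}, the flow is a smooth graph over $P$ in a backward parabolic neighborhood of $(x,0)$, up to and including time zero.
Since $P\subset S_0$, the graph function vanishes at time zero.

We make this uniform in $x$.
Write points of $\R^N$ as $(y,z)\in P\times P^\perp$.
Cover the compact set $K=\{x\in P\cap V^\perp:|x|=1\}$ by finitely many of the above neighborhoods.
This gives $C<\infty$ such that, for all sufficiently small $c>0$ and all $x\in K$, the flow in
\[
\{|y-x|<c,\ |z|<c\}\times(-c^2,0]
\]
is the graph of a function $u$ with
\begin{equation}\label{eq:bounds}
u(\cdot,0)=0,\qquad|Du|+|D^2u|+|\partial_tu|\leq C.
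\end{equation}
Fix such a $c$ with $Cc\leq\frac12$, so that \eqref{eq:bounds} implies $|u|\leq c/2$ for $-c^2<t\leq0$.
Every $x\in P$ with $d:=\dist(x,V)\geq1$ is obtained from a point of $K$ by a dilation of factor $d$ and a translation in $V$.
The flow is invariant under the corresponding parabolic dilation and translation, and these preserve \eqref{eq:bounds} because $d\geq1$.
Therefore the flow in
\[
\{\dist(y,V)>1,\ |z|<c\}\times(-c^2,0]
\]
is the graph of one smooth bounded function $u$ satisfying \eqref{eq:bounds}.

Choose a unit vector $e\in P\cap V^\perp$.
The domain of $u$ contains $H\times(-c^2,0]$, where $H$ is the half-space $\{y\in P:\langle y,e\rangle>1\}$.
By \eqref{eq:graph} and \eqref{eq:bounds},
\[
|\partial_tu-\Delta u|=|(g^{ij}-\delta^{ij})\partial_i\partial_ju|\leq C'|Du|.
\]
Theorem \ref{thm:ess} gives $u\equiv0$ on $H\times(-c^2,0]$.
So at time $-c^2/2$ the support of the flow agrees with $P$ in the open set $H\times\{|z|<c\}$.
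After scaling, tameness yields $S=P$.
\end{proof}

\begin{Remark}
Lemma \ref{lem:tame}\textup{(a)} uses cyclicity to exclude triple junctions, which do obstruct the conclusion.
The shrinking lens network in the plane consists of two collinear rays joined by two arcs, and its time-zero slice is a full line.
Its Gaussian density is numerically about $1.79$; see \cite{MNPS}.
\end{Remark}

\section{Proof of the main theorems}\label{sec:proofs}
We first pass from Proposition \ref{prop:rigidity} to a uniform estimate by compactness.

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Suppose the theorem fails along a sequence $\delta_i\to0$.
We obtain flows $\M_i$, scales $r_i$ and planes satisfying \eqref{eq:shadow}, together with points $X_i=(x_i,t_i)$ in the stated range such that $\rho(X_i)<\delta_ir_i$.

In case (b) all the $\M_i$ are the given flow, and we make two reductions.
For each $T'<T$, smoothness and embeddedness give $\rho(x,t)\geq c(F,T')\sqrt t$ for $0<t\leq T'$.
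Since $t_i\geq r_i^2/2$, it follows that $t_i\to T$.
Next, replacing $(\delta_i,r_i)$ by $(\sqrt{\delta_i},\sqrt{\delta_i}\,r_i)$ leaves $\delta_ir_i$ unchanged and preserves \eqref{eq:shadow}.
So we may assume $r_i\to0$.

In both cases put $\M_i':=r_i^{-1}(\M_i-X_i)$.
Its regularity scale at the origin is less than $\delta_i$.
By Theorem \ref{thm:compactness}, a subsequence converges in $B(0,1)\times(-1,0)$ to an integral Brakke flow $\M'$.
We may assume that the rescaled planes converge to a plane $P$ through the origin.
By \eqref{eq:shadow}, each point of $(P\cap B(0,1))\times\{0\}$ is a limit of points at which $\M_i'$ has Gaussian density at least one.
Hence $P\cap B(0,1)\subset M'_0$.

Let $S$ be a tangent flow of $\M'$ at $(0,0)$.
Then $P\subset S_0$.
We claim that $S$ is completely tame.
In case (a), $S$ and its iterated tangent flows are cyclic and have entropy at most $\Lambda$, so Lemma \ref{lem:tame}(a) applies.
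In case (b), a diagonal argument shows that each of them is a blow-up limit of $F$.
By Theorem \ref{thm:bk} and self-similarity, each is a smooth properly embedded surface of multiplicity one, so Lemma \ref{lem:tame}(b) applies.
This proves the claim, and Proposition \ref{prop:rigidity} gives $S=P$.

A further diagonal argument gives a subsequence and scales $s_i\to0$, tending to zero slowly enough that
\[
\delta_i/s_i\to0\qquad\text{and}\qquad s_i^{-1}\M_i'\to P.
\]
Each of these flows reaches the origin at time zero.
By Theorem \ref{thm:brakke}, the regularity scale of $\M_i'$ at the origin is at least $s_i$ for large $i$.
This is a contradiction, since it is less than $\delta_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:detect}]
Near a regular point, $M_t$ is a smooth $n$-dimensional graph.
Conversely, suppose $M_t$ contains an $n$-dimensional $C^1$ submanifold through $x$.
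Then \eqref{eq:shadow} holds at $(x,t)$ for all small $r$, with $P$ its tangent plane.
So $\rho(x,t)>0$.
\end{proof}

It remains to convert Theorem \ref{thm:eps} into a statement along the trajectories of a smooth flow.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:surfaces} and Corollary \ref{cor:derivatives}]
Let $\delta$ be given by the appropriate case of Theorem \ref{thm:eps}, and set $s:=\delta\alpha r$.
Fix $p\in B_{t_0}(p_0,(1-\alpha)r)$ and write $x:=F(p,t_0)$.
Then $B(x,s)\subset B(F(p_0,t_0),r)$.
The ball $B_{t_0}(p,s)$ lies in $B_{t_0}(p_0,r)$ and does not meet $\partial\Sigma$.
By \eqref{eq:hyp}, its geodesics have curvature at most $(\alpha r)^{-1}$ as curves in $\R^N$.
Thus, at time $t_0$,
\[
|F(\exp_pv)-x-dF(v)|\leq\frac{|v|^2}{2\alpha r}\leq\delta s\qquad\text{for all }v\in T_p\Sigma\text{ with }|v|<s.
\]
Also $F(\exp_pv)\in B(x,s)$.
So \eqref{eq:shadow} holds at scale $s$, with $P$ the tangent plane at $p$.

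Theorem \ref{thm:eps} gives $\rho\geq\delta s$ at all points $(y,t)$ of the flow with $|y-x|\leq\delta s$ and $|t-t_0|\leq(\delta s)^2$.
Near such a point, $F(\cdot,t)$ is a local diffeomorphism onto the graph in the definition of $\rho$.
Hence \eqref{eq:scale} applies to $F$.
Taking $(y,t)=(x,t_0)$ proves Corollary \ref{cor:derivatives}.

As long as $F(p,t)$ stays in this region, we have $|\partial_tF(p,t)|\leq\sqrt n\,|A|\leq\sqrt n\,(\delta s)^{-1}$.
It therefore stays there for all $t\in I$ with $|t-t_0|\leq(\delta s)^2/(2\sqrt n)$.
This proves \eqref{eq:concl} with $\epsilon=\delta^2\alpha/(2\sqrt n)$.
\end{proof}

\section{Proof of \texorpdfstring{Theorem \ref{thm:sharp}}{sharpness}}\label{sec:examples}
Taking a product with a Euclidean space preserves the entropy bound, the hypothesis \eqref{eq:hyp} and the failure of \eqref{eq:concl}.
In part (1) we may then restrict to a compact domain whose boundary stays outside $U$, and we may enlarge the ambient space.
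So it suffices to prove part (1) for surfaces in $\R^4$ and part (2) for plane curves.
We may also assume $\epsilon<1$.

\subsection{A moving branch point}
Let $z_k=x_k+iy_k$ be the coordinates of $\C^2$, with standard complex structure $J_0$ and K\"ahler form $\omega$.
Put $e:=\partial_{x_1}$ and define real $2$-forms $\beta,\gamma$ by
\[
\gamma+i\beta=e^{iy_1}dz_1\wedge dz_2.
\]
At each point, $\omega,\beta,\gamma$ are orthogonal self-dual forms of equal length.
So $\gamma$ is the fundamental form of a smooth orthogonal almost complex structure $J$, and $\omega$ and $\beta$ vanish on every $J$-complex line.
An immersed $J$-holomorphic curve is therefore Lagrangian, with Lagrangian angle $\theta=-y_1$.
This is the known angle condition for a Lagrangian translator (see \cite{NT13}).
Indeed,
\[
\bH=J_0\nabla\theta=-J_0(\partial_{y_1}^\top)=e^\perp.
\]

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
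Fix $r\geq10^3\epsilon^{-2}$ and $R:=20r^2$.
The real plane $\{y_1=y_2=0\}$ is $J$-holomorphic, and so is its branched double cover
\[
f_0(\zeta)=R\,(\operatorname{Re}\zeta^2,\operatorname{Im}\zeta^2)\in\R^2\subset\C^2,\qquad|\zeta|\leq1.
\]
By Theorem \ref{thm:st} there are $J$-holomorphic immersions $f_j\to f_0$ in $C^1$.
Elliptic regularity makes the convergence smooth on compact subsets of the open disc.
Below, $j$ is large and $o(1)$ refers to $j\to\infty$.

Let $\Sigma:=\{|\zeta|^2\leq\frac12\}$, and let $\phi_t$ be the flow of the vector field $-e^\top$ induced by $f_j$.
This field has length at most one.
So for $|t|\leq r^2$, the map $\phi_t$ is defined on $\Sigma$ and takes values in $\{|f_0|\leq\frac34R\}$.
Then
\[
F(p,t):=f_j(\phi_t(p))+te,\qquad(p,t)\in\Sigma\times[-r^2,0],
\]
satisfies $\partial_tF=e^\perp=\bH$.
Choose $p_0$ with $f_0(p_0)=-2re$, and put $t_0=0$ and $U=B(F(p_0,0),r)\subset B(0,4r)$.
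On $\partial\Sigma$ we have $|F|\geq R/2-r^2-1>4r$.
Thus $F$ is a smooth flow in $U$.

We verify the hypotheses of Theorem \ref{thm:main}.
The ball $B_0(p_0,r)$ lies in the compact set $\{r/2\leq|f_0|\leq4r\}$, on which $f_0$ is a totally geodesic immersion.
So $|A|=o(1)$ there at time zero, and \eqref{eq:hyp} holds.
For the entropy, let $\sigma_j$ be the area measure of $f_j$ on $\R^4$, and fix $s_0\in(0,1)$ with $2e^{s_0}<\Lambda$.
The $C^1$ convergence gives
\[
\sigma_j(B(x,s))\leq(2+o(1))\pi s^2,
\]
uniformly in $x\in\R^4$ and $s\geq s_0$.
Since $|\bH|\leq1$, the monotonicity formula extends this bound, with an extra factor $e^{s_0}$, to all smaller balls meeting $B(0,R/2)$.
Gaussian integrals are averages of area ratios, and $U-te\subset B(0,R/2)$ for $|t|\leq r^2$.
Hence the entropy of $F$ in $U$ is at most $\Lambda$.

Suppose that \eqref{eq:concl} holds for infinitely many $j$.
Since $2r\leq(\epsilon r)^2$, the induced metrics $g(t)$ satisfy
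\[
|A|\leq(\epsilon r)^{-1},\qquad|\partial_tF|\leq2(\epsilon r)^{-1},\qquad|\partial_tg|\leq4(\epsilon r)^{-2}\qquad\text{on }B_0(p_0,r/2)\times[-2r,0].
\]
During this time $p_0$ moves by at most $4/\epsilon$, and lengths change by a factor less than $2$.
So $|A|\leq1$ on $B_{-2r}(p_0,r/4)$ at time $-2r$.
Equivalently, $f_j$ has $|A|\leq1$ on its intrinsic ball of radius $r/4$ about $\zeta_j:=\phi_{-2r}(p_0)$.
Moreover,
\[
|f_j(\zeta_j)|=|F(p_0,-2r)+2re|\leq4/\epsilon+o(1).
\]
The segment from $0$ to $\zeta_j$ has length $|f_0(\zeta_j)|+o(1)<r/8$ in the metric induced by $f_j$.
It follows that $f_j$ has $|A|\leq1$ on the fixed disc $D:=\{|f_0|\leq\frac1{10}\}$.

The area of $f_j|_D$ tends to $2\pi/100$, so its total Gauss curvature has absolute value less than $1$.
On the other hand, $f_j|_{\partial D}$ converges smoothly to a doubly covered circle in a plane, so its total geodesic curvature tends to $4\pi$.
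By Gauss--Bonnet, the total Gauss curvature tends to $-2\pi$.
This contradiction shows that \eqref{eq:concl} fails for all large $j$.
\end{proof}

\subsection{A folded curve}
In the second example two folds run toward each other and cancel.
Ancient solutions with such folds were constructed by Angenent--You \cite{AY21}.
A cruder construction is enough here.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
For large $L$, let $\Gamma_L$ be the following smooth embedded curve in the strip $\{|y|\leq1\}$, periodic in $x$ with period $5L$.
Starting at $(-2L,-1)$, it runs along $y=-1$ to $x=L$, turns back and runs along $y=0$ to $x=-L$, turns again and runs along $y=1$ to $x=2L$, and then descends to $y=-1$.
The turns and the descent have shapes independent of $L$.
So the length ratios of $\Gamma_L$ are bounded independently of $L$.
By Huisken's monotonicity formula, the entropy of its flow is at most an absolute constant $\Lambda_0$.

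The flow stays in the strip and descends to a flow of noncontractible embedded curves in a flat torus.
By Theorem \ref{thm:grayson} it exists for all time and its curvature tends to zero.
Since the curve stays in the strip, its tangent becomes uniformly horizontal.
Hence there is a first time $T_L$ at which the curve is the graph of a function $u$ with $|u_x|\leq1$.
At that time $\max|u_x|=1$.

We claim that $T_L\to\infty$.
Initially the point $(0,-\frac12)$ lies in the upper component of the complement of the curve, and $(0,\frac12)$ lies in the lower one.
This is impossible for a graph.
Surround each of these points by a translate of the shrinking oval
\[
\cos(2\pi y)=e^{4\pi^2(t-a)}\cosh(2\pi x),\qquad|y|<\tfrac14,\qquad a:=L/(4\pi).
\]
For large $L$ the two ovals are disjoint from $\Gamma_L$ at $t=0$, and they survive until time $a$.
By the avoidance principle the curve crosses neither point before then.
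So $T_L\geq a$.

For $t\geq T_L$ the curve remains a graph, with $|u|\leq1$, $|u_x|\leq1$ and $u_t=u_{xx}/(1+u_x^2)$.
The interior estimates of \cite{EH91} give scale-invariant H\"older bounds for the coefficient of this equation.
Schauder estimates and $|u|\leq1$ then give
\[
|u_{xx}|(\cdot,T_L+s)\leq C/s\qquad\text{for all }s>0,
\]
with $C$ absolute.
Put $r:=\sqrt{T_L}$ and $t_0:=T_L+Cr$.
Then \eqref{eq:hyp} holds at every point.

At time $T_L$, the conditions $\max|u_x|=1$ and $|u|\leq1$ force $|u_{xx}|\geq\frac18$ somewhere.
So there is a point $p_0$ with $|A|(p_0,T_L)\geq\frac1{24}$.
For large $L$ we have $t_0-T_L\leq(\epsilon r)^2$ and $(\epsilon r)^{-1}<\frac1{24}$.
Thus \eqref{eq:concl} fails.
\end{proof}

\appendix
\section{Preliminaries}\label{sec:prelim}
We list the known results used above.
All Brakke flows are integral and $n$-dimensional.
By the localized form of Huisken's monotonicity formula, $\Theta$ is upper semicontinuous, is at least $1$ on the spacetime support of the flow, and vanishes elsewhere \cite{Ec04,Il94}.
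In diagonal arguments we use weak convergence of the measures $d\mu_t\,dt$, which is metrizable, and then pass to a subsequence by the next theorem.

\begin{Theorem}[Compactness \cite{Il94,Wh97,Wh09}]\label{thm:compactness}
A sequence of Brakke flows $\M_i$ with locally uniform mass bounds, on domains exhausting $U\times(a,b)$, has a subsequence converging there to a Brakke flow $\M$.
Upper bounds on entropy and the property of being cyclic pass to the limit.
If $X_i\to X\in U\times(a,b]$, then $\Theta_{\M}(X)\geq\limsup\Theta_{\M_i}(X_i)$.
A limit of cyclic integral varifolds with locally uniformly bounded mass and first variation is also cyclic.
\end{Theorem}

\begin{Theorem}[Tangent flows \cite{Il95,Wh97}]\label{thm:tangent}
If $x\in M_t$ and $s_i\to0$, then a subsequence of $s_i^{-1}(\M-(x,t))$ converges at negative times to the flow of a nonzero shrinker.
Every nonzero shrinker $S$ generates a Brakke flow, and its Gaussian area satisfies
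\[
(4\pi)^{-n/2}\int e^{-|x|^2/4}\,dS=\Theta(0,0)\geq1.
\]
Every tangent flow of $S$ at a point $(x,0)$ with $x\neq0$ is translation invariant along $\R x$.
\end{Theorem}

We need Brakke's regularity theorem up to the final time, as proved by Stuvard--Tonegawa.
Unit density, which is assumed there, follows in the situation below from the monotonicity formula.

\begin{Theorem}[Local regularity \cite{Br78,KT14,ST24}]\label{thm:brakke}
Suppose the Brakke flows $\M_i$ converge on $\R^N\times(-\infty,0)$ to a static plane $P$ of multiplicity one, and $\Theta_{\M_i}(0,0)\geq1$.
Then $\rho_{\M_i}(0,0)\geq1$ for large $i$, and the graphs in the definition of $\rho$ can be taken over $P$.
\end{Theorem}

\begin{Theorem}[Multiplicity one \cite{BK23}]\label{thm:bk}
Let $\M$ be a smooth flow of closed embedded surfaces in $\R^3$ on $[0,T)$.
Consider a blow-up limit of $\M$, that is, a limit of $s_i^{-1}(\M-(x_i,t_i))$ with $s_i\to0$, $t_i\leq T$ and $t_i\to T$.
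At almost every negative time, it is a smooth properly embedded surface of multiplicity one.
\end{Theorem}

The case $t_i=T$ reduces to $t_i<T$ by moving the base time by $o(s_i^2)$.

\begin{Theorem}[Backward uniqueness {\cite[Theorem 5.1]{ESS03}}]\label{thm:ess}
Let $H\subset\R^n$ be a half-space and let $u:H\times(-\tau,0]\to\R^m$ be smooth, with $u$, $Du$, $D^2u$ and $\partial_tu$ bounded.
If $|\partial_tu-\Delta u|\leq C(|u|+|Du|)$ and $u(\cdot,0)=0$, then $u\equiv0$.
No condition is imposed on $\partial H$.
\end{Theorem}

\begin{Theorem}[\cite{SuT12}]\label{thm:st}
A smooth $J$-holomorphic map from the closed disc to a smooth almost complex manifold of real dimension at least four is a $C^1$ limit of $J$-holomorphic immersions.
\end{Theorem}

\begin{Theorem}[\cite{Gr89}]\label{thm:grayson}
Under curve shortening flow, a smooth embedded closed curve in a closed surface either shrinks to a point in finite time, or exists for all time with curvature tending uniformly to zero.
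\end{Theorem}

\end{document}
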